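# Zero temperature correlation energy of trapped Bose gases throughout the Thomas-Fermi regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading deviation from Gross-Pitaevskii theory of the exact ground state energy of $N$ bosons in a harmonic trap. For a dilute gas in the Thomas-Fermi regime, the energy is *higher* by the fraction $\frac{7\sqrt2}{480}(15Na)^{6/5}/N$, where $a$ is the scattering length in oscillator units. This is the Lee-Huang-Yang correction predicted by the local density approximation, and it dominates the decrease $3/(5N)$ obtained from center-of-mass correlations. We prove matching upper and lower bounds. They cover repulsive finite-range forces including hard spheres, hold in anisotropic traps, and allow $Na$ to diverge arbitrarily slowly with $N$.

&nbsp;

Experiments on trapped condensates are commonly done with gases that are dilute, yet interact strongly enough to spread far beyond the oscillator length. Gross-Pitaevskii (GP) theory describes this Thomas-Fermi regime well [1]. This paper finds the leading error of the GP energy there, starting from the $N$-body Schrödinger equation.

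We measure energies in units of $\hbar\bar\omega$, where $\bar\omega$ is the geometric mean of the trap frequencies, and lengths in the corresponding oscillator length. With $\lambda_\alpha=\omega_\alpha/\bar\omega$,

$$H=\frac12\sum_{i=1}^N\Big(-\Delta_i+\sum_{\alpha=1}^3\lambda_\alpha^2x_{i\alpha}^2\Big)+\sum_{i<j}v(x_i-x_j).\tag{1}$$

The potential $v$ is radial and takes values in $[0,\infty]$. It has scattering length $a>0$ and range $R\le C_0a$, with $C_0$ fixed. We compare the bosonic ground state energy $E_0$ with

$$E_{\rm GP}=\min_{\int\varphi^2=N}\int\Big(\tfrac12|\nabla\varphi|^2+\tfrac12\sum_\alpha\lambda_\alpha^2x_\alpha^2\varphi^2+2\pi a\varphi^4\Big),\tag{2}$$

and write $\mu=dE_{\rm GP}/dN$.

Strunz [2] replaced $v$ by a contact interaction and correlated the atoms through their center of mass. His trial energy at large $N$ is $(1-\frac3{5N})$ times the mean field value. The local density approximation, applied to the Lee-Huang-Yang (LHY) formula [3], instead predicts an increase [1,4]. An increase is also seen in Monte Carlo calculations [5].

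Rigorously, $E_0/E_{\rm GP}\to1$ is known both at fixed $Na$ and in the Thomas-Fermi limit [6]. At fixed $Na$, the next term was obtained for integrable potentials by Nam and Triay and by Brennecke, Schlein and Schraven [7]. For the homogeneous gas the LHY formula is a theorem [8,9], with the upper bound for hard cores completed in 2026 [10].

These results do not settle the trapped problem for $Na\to\infty$. The kinetic energy of $\varphi$ alone is at least of order $N/\mu$, and is negligible against the LHY term only if $Na\gg\sqrt N$. One therefore cannot simply treat the cloud as a collection of homogeneous boxes.

We consider any sequence of systems with

$$\mu a^2\to0,\qquad \max_\alpha\lambda_\alpha/\mu\to0.\tag{3}$$

The first condition says that the gas parameter is small, and the second is the Thomas-Fermi condition. No relation between the two rates is assumed. Our result is that

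$$\boxed{\,E_0=E_{\rm GP}+\Big(\frac{\sqrt2}{12}+o(1)\Big)\mu^4 .}\tag{4}$$

The coefficient is the predicted one [1,4]. To our knowledge, its proof is new. After some preparation, we derive the upper bound in (10)–(21) and the lower bound in (22)–(42).

For the proof we use $\mu$ as the unit of energy and the healing length $(2\mu)^{-1/2}$ as the unit of length, keeping the names $a,R,v$. The one-body operator becomes $-\Delta+V$, with $V=\sum\varepsilon_\alpha^2x_\alpha^2$ and $\varepsilon_\alpha=\lambda_\alpha/2\mu$. Condition (3) now reads $a\to0$, $\varepsilon=\max\varepsilon_\alpha\to0$. For the positive minimizer $\varphi$, put $\rho=\varphi^2$ and $m=8\pi a\rho$, so that

$$(-\Delta+V+m-1)\sqrt m=0.\tag{5}$$

Let $\Omega\to\infty$ be the volume of $\{V\le1\}$, let $m_0=(1-V)_+$, and abbreviate $\int_p=(2\pi)^{-3}\int d^3p$. Since $\int m_0^{5/2}=5\pi^2/(64\,\varepsilon_1\varepsilon_2\varepsilon_3)$, claim (4) is equivalent to

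$$E_0-E_{\rm GP}=\int e(m_0)\,dx+o(\Omega),\tag{6}$$

$$e(m)=\frac12\int_p\Big[\sqrt{p^4+2mp^2}-p^2-m+\frac{m^2}{2p^2}\Big]=\frac{2\sqrt2}{15\pi^2}m^{5/2}.$$

We need a few properties of $m$. As $\sqrt V$ has Lipschitz constant $\varepsilon$, the Feynman-Kac formula gives, for fixed $t$ and small $\varepsilon$,

$$e^{-t(-\Delta+V-1)}1\le2e^{t[1-(1-\varepsilon)V]}.\tag{7}$$

Furthermore,

$$m\lesssim e^{-V},\qquad\|m-m_0\|_\infty\to0,\qquad\frac{|\nabla\rho|^2}{\rho^2}+\frac{|\nabla^2\rho|}{\rho}\lesssim1+V.\tag{8}$$

Indeed, $m\le1$ by the maximum principle. Then (7) gives the first bound, as well as $m\to0$ where $V\ge1+\eta$. Where $V\to\tau$, local limits of $m$ solve (5) on all of space with $V=\tau$, and hence are at most $(1-\tau)_+$. Multiples of the Dirichlet ground state of a large ball are subsolutions and give the reverse inequality. The last bound follows from the Harnack and Schauder estimates on balls of radius $(1+V)^{-1/2}$. By elliptic regularity its left side tends to zero where $V\le1-\eta$. In particular, $aN$ is of order $\Omega$.

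Let $f_0=1-u_0$ be the zero energy scattering solution. It satisfies $0\le u_0\le a/r$, $|\nabla u_0|\le a/r^2$ and $\int(|\nabla f_0|^2+\frac12vf_0^2)=4\pi a$.

Both bounds start from the following consequence of (5), used in [6]. We have $E_{\rm GP}-N=-4\pi a\int\rho^2$, and any normalized $n$-particle state $\Psi=F\prod\varphi(x_i)$ obeys

$$K:=\langle H-n\rangle+4\pi a\!\int\!\rho^2=\sum_i\int|\nabla_iF|^2\prod_j\rho(x_j)+\Big\langle\sum_{i<j}v_{ij}-\sum_im(x_i)\Big\rangle+4\pi a\!\int\!\rho^2.\tag{9}$$

For $n=N$, $K$ is the excess of the energy over $E_{\rm GP}$.

We first prove the upper bound, using a pair-correlated wave function with a phonon tail [11]. Call $\kappa$ admissible if it is smooth, radial, compactly supported and positive definite, with $0\le\kappa\le\kappa(0)=1$. Fix finitely many admissible $\kappa_j$. Fix also smooth $\theta_j\ge0$, constant on $[2,\infty)$, with $\sum\theta_j^2=1$. With $r=|x-y|$, set

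$$\kappa(x,y)=\sum_j\theta_j(V(x))\theta_j(V(y))\kappa_j(r),\qquad f(x,y)=f_0(r)+a\,\chi(r/R)\frac{1-\kappa(x,y)}r .\tag{10}$$

Here $\chi$ increases smoothly from $0$ to $1$ on $[1,2]$. Near a point with $V=\tau$, the kernel approaches $\kappa_\tau=\sum\theta_j(\tau)^2\kappa_j$.

Put $u=1-f$ and $U=2a\kappa/r$. Both have bounded range, and $U=2u$ for $r\ge2R$. We have $0\le u\lesssim\min(1,a/r)$ and $|\nabla u|\lesssim a/r^2$. The kernel $U$ defines a uniformly bounded, nonnegative operator $\mathsf U$ on $L^2(\rho\,dx)$. The trial state, with exactly $N$ atoms, is

$$\Psi\propto\prod_i\varphi(x_i)e^{\bar u(x_i)}\prod_{i<j}f(x_i,x_j),\qquad\bar u(x)=\int u(x,y)\rho_y\,dy.\tag{11}$$

To evaluate its energy, we define for each configuration $X$ of at most $N$ points

$$G_x(X)=\lambda(X)e^{2\bar u(x)}\prod_{y\in X}f(x,y)^2,\qquad\int\rho\,G=N.\tag{12}$$

The second equation fixes $\lambda$. The function $\bar u$ is bounded, $\int\rho\sum_{y\in X}u(\cdot,y)\lesssim N$, and the set where some $u(\cdot,y)>\frac12$ has $\rho$-mass $O(Na^2)$. Hence $\lambda$, $1/\lambda$ and $G$ are bounded. Removing one point changes $\lambda$ by $O(1/N)$.

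Given the configuration $X'$ of the other atoms, the law of $x_1,\dots,x_k$ is $N^{-k}\prod\rho_{x_i}G_{x_i}(X')\prod f^2$, up to a factor $1+O(1/N)$. Also $\langle|G_y(X)-G_y(X')|\rangle\lesssim1/N$. Therefore the $k$-point density, weighted with $G_{y_1}\cdots G_{y_l}$, equals

$$\prod_i\rho_{x_i}\prod_{i<j}f(x_i,x_j)^2\Big[\prod_{i,j}f(x_i,y_j)^2\Big\langle\prod_iG_{x_i}\prod_jG_{y_j}\Big\rangle+O(1/N)\Big].\tag{13}$$

This is a fixed-$N$ form of the Georgii-Nguyen-Zessin identity [12]. For the "innovation" $M(h)=\sum_ih(x_i)-\int\rho Gh$, familiar from point process statistics [12], it gives

$$\langle M(h)M(h')\rangle=\int\rho hh'\langle G\rangle+\iint\rho_x\rho_yh_xh'_y(1-f^2)\langle G_xG_y\rangle+O\Big(\frac{\int\rho|h|\int\rho|h'|}N\Big).\tag{14}$$

If $h$ is bounded and supported in a ball of fixed radius, it also gives

$$\langle M(ah)^4\rangle\lesssim a^2+1/N=o(a).\tag{15}$$

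To see (15), note that each coincidence of atoms costs a factor $a$. With one coincidence, the alternating sum leaves a factor $1-f^2$ between the other two points, which costs another $a$. With none, expand in the factors $1-f^2$. Graphs with an isolated vertex cancel, and the others have at least two edges.

Next we show that $D=G-1$ responds linearly to $M$. Define

$$w_\tau=\frac{(1-\tau)_+}{4\pi}\widehat{\kappa_\tau/r}\ge0,\qquad\hat h_\tau=\frac{2\,\widehat{\kappa_\tau/r}}{1+w_\tau}.$$

Approximate $h_\tau$ within $\eta$ in $L^2$, uniformly in $\tau$, by a bounded continuous family $\tilde h_\tau$ supported in a fixed ball. Set $D^0_x=-M(a\tilde h_{V(x)}(x-\cdot))+d$, with $d$ chosen so that $\int\rho D^0=0$. The variable $d$ is bounded, and $\langle d^2\rangle\lesssim1/N$ by (14). In the norm of $L^2(\rho\,dx)$, we claim

$$\langle\|D-D^0\|^2\rangle\le(C\eta^2+o(1))\,\Omega.\tag{16}$$

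For the proof, write

$$t_x=\log\lambda-\sum_iU(x,x_i)+\int U(x,y)\rho_y\,dy=\log\lambda-M(U(x,\cdot))-(\mathsf UD)_x .$$

This quantity is bounded above. Let $\Phi(t)=\min(e^t,C)-1$, with $C$ large. Since $|f^2-e^{-U}|\lesssim\min(1,a^2/r^2)$, (13) gives $\langle(D_x-\Phi(t_x))^2\rangle\lesssim a^2$. Moreover,

$$t-D^0=\log\lambda-\mathsf U(D-D^0)-\mathcal R,\qquad\mathcal R_x=D^0_x+(\mathsf UD^0)_x+M(U(x,\cdot)).\tag{17}$$

By (8) and the choice of $h_\tau$, we have $\mathcal R_x=M(ar_x)+O(|d|)$ with $\|r_x\|_{L^2(dy)}\le C\eta+o(1)$. By (14) and (15), the quantity $\delta=\|D-\Phi(t)\|+\|(D^0)^2\|+\|\mathcal R\|$ therefore satisfies $\langle\delta^2\rangle\le(C\eta^2+o(1))\Omega$.

Distinguishing $|D^0|\le1$ from $|D^0|>1$, we find pointwise

$$|\log\lambda|\lesssim|\Phi(t)-\Phi(D^0)|+|t-D^0-\log\lambda|+(D^0)^2.$$

Thus $\|t-D^0\|\lesssim\|D-D^0\|+\delta$. Now pair (17) with $D-D^0$, which is orthogonal to constants. Since $\mathsf U\ge0$ and $\Phi$ is nondecreasing and Lipschitz, we obtain

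$$\|\Phi(t)-\Phi(D^0)\|^2\lesssim\delta\,(\|D-D^0\|+\delta).$$

Hence $\|D-D^0\|\lesssim\delta$, which proves (16).

In particular $\langle\|D\|^2\rangle\lesssim\Omega$. After integration over the cloud, we may thus replace $G$ by $1$ in (14). The local covariance $\rho\langle D_xD_y\rangle$ then has the Fourier transform

$$(a\rho\hat h_\tau)^2(1+w_\tau)\longrightarrow\frac{w_\tau^2}{1+w_\tau}.\tag{18}$$

Using (18) in the integrals below causes errors $(O(\eta)+o(1))\Omega$, by (16) and dominated convergence with (8).

We can now insert (11) and (13) into (9). Each term is $O(N)$ in absolute value, so the errors of (13) contribute $O(1)$. With $\mathcal E_{xy}=|\nabla_xf|^2+\frac12vf^2$,

$$K=\iint\rho_x\rho_y\mathcal E_{xy}\langle G_xG_y\rangle-8\pi a\!\int\!\rho^2\langle G\rangle+4\pi a\!\int\!\rho^2+T_3+O(1),\tag{19}$$

$$T_3=\iiint\rho_x\rho_y\rho_z\,\nabla_xu_{xy}\!\cdot\!\nabla_xu_{xz}\Big\langle G_x\big[(f_{yz}^2-1)f_{xy}f_{xz}G_yG_z+(f_{xy}G_y-1)(f_{xz}G_z-1)\big]\Big\rangle.$$

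In the first term we use $2\rho_xG_x\rho_yG_y\le\rho_x^2G_x^2+\rho_y^2G_y^2$. With $P_\tau=(1-\kappa_\tau)/r$,

$$\tfrac12\int(\mathcal E_{xy}+\mathcal E_{yx})\,dy=4\pi a+a^2\|\nabla P_{V(x)}\|_2^2+o(a^2).$$

The cross term drops out because $P_\tau(0)=P_\tau(\infty)=0$. The first three terms of (19) are therefore at most

$$4\pi a\int\rho^2\langle D^2\rangle+\int a^2\rho^2\|\nabla P_V\|_2^2+o(\Omega).$$

The first part of $T_3$ is $O(\Omega)$ in absolute value. In it we may replace $f_{yz}^2-1$ by $-U_{yz}$ and the other factors in the expectation by $1$.

In the second part, $f_{xy}G_y-1=D_y-u_{xy}G_y$. The last term is negligible because $\int\rho\,u|\nabla u|\lesssim a|\log a|$. We then replace $D$ by $D^0$ using (16), and $G_x$ by $1$ using (15) and the Cauchy-Schwarz inequality. Applying (18) and letting $\eta\to0$, we obtain $K\le\int\mathcal F(m_0,\kappa_V)\,dx+o(\Omega)$, where

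$$\mathcal F(m,\kappa)=\int_p\Big[\frac{(m-p^2w)^2}{4p^2}+\frac{mw^2}{2(1+w)}-\frac{p^2w^3}{4(1+w)}\Big],\qquad w=\frac m{4\pi}\widehat{\kappa/r}.\tag{20}$$

For $w=\sqrt{1+2m/p^2}-1$, the integrands of $\mathcal F$ and of $e(m)$ both equal $p^2(w^3/4+w^4/16)$. This $w$ belongs to

$$\kappa(r)=\frac1{\pi m}\int_0^{2m}\sqrt{\frac{2m-t}t}\;e^{-r\sqrt t}\,dt .\tag{21}$$

To make (21) admissible, replace $r$ by $\sqrt{r^2+\delta^2}-\delta$, which gives a mixture of Gaussians, and multiply by an admissible function of $\delta r$. As $\delta\to0$, both $\kappa/r$ and $\nabla P$ converge in $L^2$. So the first two terms of (20) converge, and Fatou's lemma applies to the third. Thus $\inf_\kappa\mathcal F(m,\kappa)\le e(m)$.

By continuity in $m$, finitely many $\kappa_j$ achieve this bound on $[0,1]$ to any given accuracy. Choosing the overlaps of the $\theta_j$ thin proves the upper bound in (6).

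We turn to the lower bound, and reuse the auxiliary letters. We may assume $v$ bounded. Indeed, truncating $v$ at a sufficient height lowers the energy and, at fixed $m$, changes $4\pi a\int\rho^2$ by $o(\Omega)$. No estimate below depends on that height.

We use one many-body result, the bound of Lieb and Yngvason [13]. The Neumann energy of $n$ atoms in a unit cube is at least $4\pi an^2(1-CY^{1/17})$, provided $Y=4\pi na^3/3$ is small and $a\le cY^{6/17}$. The constants are uniform for $R\le C_0a$. Take $n$ of order $1/a$ and use superadditivity. It follows that for every $A$, and small $a$, this energy is at least $An-C_A/a$ for all $n$.

Let $E(n)$ be the $n$-atom ground state energy in the trap. By the preceding bound, $E(n)-n$ attains a minimum. Let $\Psi\ge0$ be the ground state at a minimizing $n$. Then $E_0-E_{\rm GP}\ge K$, and $E(n-k)\ge E(n)-k$. We first show that the $k$-point densities of $\Psi$ obey

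$$\rho^{(k)}(x_1,\dots,x_k)\le\prod_i\frac Ca\,e^{2t[1-(1-\varepsilon)V(x_i)]},\qquad k\le a^{-1/2}.\tag{22}$$

Here $t\ge0$ is any fixed number, $\varepsilon$ is small, and $C$ is independent of $t$ and $k$.

Put $\chi(x)=e^{-|x-z|}$, $S=\sum_i\chi(x_i)$ and $h_i=\chi(x_i)^{1/2}S^{k/2}$. We have

$$(h_i\Psi,[H-E(n)]h_i\Psi)=\langle|\nabla h_i|^2\rangle,\qquad H-E(n)\ge-\Delta_i+\sum_{j\ne i}v_{ij}-1.$$

Summing over $i$ gives, with $\Phi=S^{k/2}\Psi$,

$$\sum_i\int\chi(x_i)\Big(|\nabla_i\Phi|^2+\sum_{j\ne i}v_{ij}\Phi^2\Big)\lesssim\langle S^{k+1}\rangle+k^2\langle S^k\rangle.\tag{23}$$

Dividing space into unit cubes bounds the left side below by $cA\langle S^{k+1}\rangle-C_Aa^{-1}\langle S^k\rangle$. For large $A$, induction gives $\langle S^k\rangle\le(C/a)^k$.

Now use $\Psi=e^{-t[H-E(n)]}\Psi$, drop the interactions of $k$ atoms, and take the $L^2$ norm in the other variables. As in [14], this yields

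$$\sqrt{\rho^{(k)}}\le\big(e^{-t(-\Delta+V-1)}\big)^{\otimes k}\sqrt{\rho^{(k)}}.$$

At $t=1$, the Jensen and Hölder inequalities and the moment bound give $\rho^{(k)}\le(C/a)^k$. Inserting this on the right and using (7) proves (22).

It is convenient to rewrite (9) with the expectation $\mathbb E$ of the Poisson process of intensity $\rho$. Extend $F$ by zero to other particle numbers, and normalize it so that $\langle O\rangle=\mathbb E[F^2O]$. Write $F_x(X)=F(X+x)$ and $F_{xy}(X)=F(X+x+y)$. We repeatedly use Mecke's formula [12],

$$\mathbb E\sum_{x\in X}h(x,X-x)=\int\rho_x\,\mathbb E\,h(x,X)\,dx .$$

It gives $\rho^{(2)}=\rho_x\rho_y\mathbb EF_{xy}^2$ and

$$K=\int\rho\,\mathbb E|\nabla F_x|^2+\frac12\iint\rho_x\rho_yv\,\mathbb EF_{xy}^2-8\pi a\Big\langle\sum_i\rho(x_i)\Big\rangle+4\pi a\int\rho^2.\tag{24}$$

Fix a small length $b$, to be sent to zero last. Let $s=b^{-3}s_1(\cdot/b)$ be a smooth radial probability density supported in $|x|<b$. Put $\sigma_z(x)=s(x-z)\rho_x^2$, $|\sigma_z|=\int\sigma_z$ and $\bar\sigma_z=\sigma_z/|\sigma_z|$. Define a pair average, a relative density and a local variance:

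$$B_z=\iint\bar\sigma_z(x)\bar\sigma_z(y)F_{xy},\qquad\nu_z=\sum_{x\in X}\frac{\bar\sigma_z(x)}{\rho_x},\qquad W_z=\frac{\rho_z^-}{b^3}\int_{|x-z|<3b}|F_x-(s*F)_z|^2dx.\tag{25}$$

Here $\rho_z^-$ is the minimum of $\rho$ on the ball of radius $12b$ about $z$. Let $n_z$ count the atoms in that ball.

The symbol $\Lambda$ stands for a fixed power of $\max\rho/\min\rho$ on the ball, and may change from line to line. By (8), $\Lambda\le\exp(C\sqrt{1+V(z)})$. We write $o_z$ for terms bounded by $C_b\,a\,e^{-cV(z)}$. Constants in $\lesssim$ do not depend on $b$.

The role of (22) is to give

$$\Lambda\,\mathbb E[(an_z/b^3)^jW_z]\lesssim\mathbb EW_z+o_z,\qquad j=1,2.\tag{26}$$

This is immediate on the event $n_z\le C_1b^3e^{-V(z)/100}/a$. By Mecke's formula, the complementary event contributes at most $C_b\Lambda\langle n_z^3\mathbf 1_{\rm complement}\rangle$. The $k$th factorial moment of $n_z$ is at most $(Cb^3e^{-V(z)/2}/a)^k$. If $e^{-V(z)}\ge a^{25}$, take $k=\lfloor a^{-1/2}\rfloor$ and $C_1=4C$; Markov's inequality then gains a factor $2^{-k}$. Otherwise the moments with $k\le3$ are already $o_z$.

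Averaging $F_{xy}$ in one variable at a time, we deduce from (26) that

$$\Lambda\,a\rho_z^2\,b^{-6}\iint_{|x-z|,|y-z|<3b}\mathbb E|F_{xy}-B_z|^2\lesssim\mathbb EW_z+o_z.\tag{27}$$

We now remove the short-range scattering by completing a square. The idea comes from Brooks' treatment of the homogeneous gas [15], which has precursors in [9]. In a trap, the square must be chosen so that the terms of order $1/a$ cancel exactly, whatever the shape of $\rho$. Let $g=vf_0$ and

$$j_z(x,y)=\nabla\big[u_0-a\,s*|\cdot|^{-1}\big](x-y)+4\pi a(y-z)\int_0^1s(x-z-t(y-z))\,dt,$$

$$J_z(x,y)=\sigma_z(y)\Big[j_z(x,y)-\int\bar\sigma_z(y')j_z(x,y')\,dy'\Big].\tag{28}$$

Direct differentiation gives $-2\,{\rm div}_xj_z=g(x-y)-8\pi a\,s(x-z)$. By Newton's theorem, $J_z$ vanishes unless $|y-z|\le b$ and $|x-z|\le2b$. It satisfies

$$-2\,{\rm div}_xJ_z=\sigma_z(y)[g(x-y)-g*\bar\sigma_z(x)],\qquad\int J_z\,dy=0,\qquad|J_z|\lesssim\frac{\Lambda a\rho_z^2}{b^3|x-y|^2}.\tag{29}$$

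Set

$$Y_x(X)=-\sum_{y\in X}\int\frac{J_z(x,y)}{\rho_x\rho_y}B_z(X-y)\,dz,\qquad\mathcal T=\int\rho\,\mathbb E|\nabla F_x-Y_x|^2,\qquad\mathcal W=\int\mathbb EW_z\,dz.$$

The kinetic term of (24) equals $\mathcal T+2\int\rho\,\mathbb E[\nabla F\cdot Y]-\int\rho\,\mathbb E|Y|^2$. In the cross term we integrate by parts with (29). In the potential term we insert $1=\int s(y-z)dz$ and use $v(F_{xy}-f_0B_z\rho_y/\rho_x)^2\ge0$. The terms containing $g(x-y)F_{xy}B_z$ cancel.

Since $v$ is radial, Taylor expansion replaces $g*\bar\sigma_z$ by $8\pi a\bar\sigma_z$, and $\int vf_0^2\rho_y/\rho_x\,dx$ by $\int vf_0^2$, with errors $o_z$ in the energy density. The cross term and the potential term together are thus at least

$$\Big(8\pi a-\frac12\int vf_0^2\Big)\int|\sigma_z|\,\mathbb EB_z^2\,dz-o(\Omega).\tag{30}$$

The square $|Y_x|^2$ is a double sum over atoms $y,y'$. Its part with $y\ne y'$ has expectation $\iint\mathbb E[Z_{zz'}(x)\cdot Z_{z'z}(x)]\,dz\,dz'$, where

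$$Z_{zz'}(x)=\rho_x^{-1}\int J_z(x,y)B_{z'}(X+y)\,dy .$$

Because $\int J_z\,dy=0$, we may subtract from $B_{z'}(X+y)$ its average against $s(y-z)$. For $|z-z'|\le10b$, the Young and Jensen inequalities, followed by (26), give

$$\Lambda\rho_z\,\mathbb E\|Z_{zz'}\|_2^2\lesssim b^{-1}\Lambda\,\mathbb E[(a\rho_z\nu_{z'})^2W_z]\lesssim b^{-1}\mathbb EW_z+o_z.\tag{31}$$

This part therefore costs at most $Cb^2\mathcal W+o(\Omega)$.

For the part with $y=y'$, define

$$\beta(y)=\rho_y^2\|\nabla u_0\|_2^2\,\mathbb E(s*B)_y^2-\int\frac{dx}{\rho_x\rho_y}\,\mathbb E\Big|\int J_z(x,y)B_z\,dz\Big|^2 .\tag{32}$$

By Jensen's inequality, this part is at most $\|\nabla u_0\|_2^2\int|\sigma_z|\mathbb EB_z^2-\int\beta$. Subtracting it from (30) leaves the coefficient $4\pi a$.

Finally, let $\alpha(z)=4\pi a|\sigma_z|\int\rho^{(1)}\bar\sigma_z^2/\rho^2$. By (27),

$$4\pi a|\sigma_z|\,\mathbb EB_z^2\ge4\pi a|\sigma_z|\langle\nu_z^2\rangle-\alpha(z)-C\,\mathbb EW_z-o_z .$$

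The identities $\int|\sigma_z|\nu_z\,dz=\sum_i\rho(x_i)$ and $\int|\sigma_z|\,dz=\int\rho^2$ complete a second square in (24):

$$K\ge\mathcal T+\mathcal D+\int(\beta-\alpha)-C\mathcal W-o(\Omega),\qquad\mathcal D=4\pi a\int|\sigma_z|\langle(\nu_z-1)^2\rangle\,dz.\tag{33}$$

No term of order $1/a$ remains in $\alpha$ or $\beta$. Indeed, the bracket in (28) equals $\mathbf 1_{r<b}\nabla u_0(x-y)+O(\Lambda a/b^2)$. The singular parts of (32) thus cancel, because the linear Taylor term of $\rho_y/\rho_x$ integrates to zero against $|\nabla u_0|^2$. With (8) and (22), we find

$$|\alpha|+|\beta|\le C_be^{-cV},\qquad\alpha,\beta\to0\ \text{ where }V\ge1+\eta.\tag{34}$$

The error $\mathcal W$ is controlled by a small fraction of $\mathcal T$:

$$\mathcal W\le Cb^2\mathcal T+Cb\,\Omega+o(\Omega).\tag{35}$$

To prove this, integrate along segments to write $F-(s*F)_z=\mathsf R_z\nabla F$ on the ball of radius $3b$. The kernel of $\mathsf R_z$ is $O(|x-x'|^{-2})$, so its norm is $O(b)$. The field $\nabla F-Y$ thus contributes $Cb^2\mathcal T$ to $\mathcal W$.

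In $\mathbb E|\mathsf R_zY|^2$, the part with $y\ne y'$ contributes $Cb^4\mathcal W+o(\Omega)$ by (31), which is absorbed for small $b$. For $y=y'$, the convolution of two inverse squares is $O(|x-y|^{-1})$. This part contributes at most $C\Lambda a^2b\sup\rho^{(2)}\lesssim b\,e^{-cV(z)}$ to $\mathbb EW_z$, with the supremum taken near $z$. This proves (35).

Tile space by cubes $Q$ of a large fixed side $L$. A subscript $Q$ will restrict the outer integral to $Q$. Then (33) and (35) give

$$K\ge\sum_Q\mathcal E_Q-Cb\,\Omega-o(\Omega),\qquad\mathcal E_Q=(1-Cb^2)\mathcal T_Q+\mathcal D_Q+\mathcal W_Q+\int_Q(\beta-\alpha).\tag{36}$$

It remains to extract the zero-point energy of the phonons from the two squares. Consider a sequence of cubes on which $V\to1-m_*$, with $m_*>0$, and let $\rho_*$ be the value of $\rho$ at the center. To bound $\liminf\mathcal E_Q$, we may pass to a subsequence on which $\mathcal E_Q$ is bounded. By (34), so are $\mathcal D_Q$ and $\mathcal W_Q$. Introduce

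$$\xi_z=\sqrt{\rho_*}\,(\nu_z-1),\qquad\bar F=L^{-3}\int_QF_x\,dx,\qquad\nu_Q=L^{-3}\sum_{x\in X\cap Q}\rho_x^{-1}.$$

In the norm of $L^2(Q)$, we have $\mathcal D_Q=\frac12m_*\langle\|\xi\|^2\rangle+o(1)$. Adding an atom at $x$ changes $\xi$ by $\rho_*^{-1/2}\pi_x$, where $\pi_x(z)=\rho_*\bar\sigma_z(x)/\rho_x=s(x-z)+o(1)$.

Chaining overlapping balls gives $\rho_*\int_Q|F_x-\bar F|^2\le C_{b,L}\int_QW_z$ for each configuration. The proof of (26), applied to the number of atoms in $Q$, gives $\mathbb E[a\rho_*\nu_QW_z]\lesssim\mathbb EW_z+o(1)$, with a constant independent of $L$. Consequently

$$\mathbb E\int_Q|F_x-\bar F|^2=O(1/\rho_*),\qquad\mathbb E\iint_{Q^2}|F_{xy}-\bar F(X+y)|^2\to0.\tag{37}$$

By (27), $B_z$ is then close in mean square to $B_{z'}$ and to $\bar F(X+y)$, for $z'$ and $y$ near $z$. Mecke's formula and $\nu_z\to1$ show that, for bounded Lipschitz $h$,

$$\mathbb E[h(\xi)\bar F^2]=\langle h(\xi)\rangle+o(1),\qquad\mathbb E[h(\xi)B_z^2]=\langle h(\xi)\rangle+o(1).\tag{38}$$

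The second relation holds in $L^1(Q,dz)$. In particular, $\rho^{(1)}/\rho\to1$ in $L^1(Q)$.

For constant $\rho$, the field $J^0(x-y)=\rho^{-2}\int J_z\,dz$ is rotation covariant, and $-2\,{\rm div}J^0=g-g*s*s$. Gauss' law gives $J^0=\nabla(u_0-u_0*s*s)$. Put $q=\hat s^2\in[0,1]$. Since $\rho_*\hat g\to m_*$, (32) and (38) give

$$\int_Q(\beta-\alpha)\to L^3\int_p\Big[\frac{m_*^2(2q-q^2)}{4p^2}-\frac{m_*q}2\Big].\tag{39}$$

We bound $\mathcal T_Q$ with a test field. Let $c(p)\ge0$ be even, smooth and compactly supported away from zero. Let $0\le\vartheta\le1$ be a smooth cutoff inside $Q$, obtained by dilating a fixed function by $L$. Set

$$\mathsf C=\vartheta\,c(-i\nabla)\,\vartheta,\qquad\Gamma(\xi)=\Theta(\|\xi\|^2/A)\,\mathsf C\xi,\qquad\Xi_x=-\frac{\sqrt{\rho_*}}{\rho_x}\nabla(s*\Gamma)(x).$$

Here $0\le\Theta\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. The derivative $\Gamma'$ is bounded uniformly in $A$, as a map from $L^2$ to any $C^k$. It equals $\mathsf C$ outside an event of probability $O(1/A)$. We let $A\to\infty$ after the limit (3), and include the resulting errors in $o(1)$.

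Let $\mathcal N=\langle\|\nabla s*\Gamma\|^2\rangle$. By (38), $\int\rho\,\mathbb E|\Xi\bar F|^2=\mathcal N+o(1)$, and hence

$$(1-Cb^2)\mathcal T_Q\ge2\int\rho\,\mathbb E[(\nabla F_x-Y_x)\cdot\Xi_x\bar F]-(1+C'b^2)\mathcal N-o(1).\tag{40}$$

The term with $\nabla F$ equals $2\sqrt{\rho_*}\,\mathbb E[\bar F\int(F_x-\bar F)\,s*\Delta\Gamma]$. By (37), we may replace $s(x-z)$ by $\bar\sigma_z(x)$, and $2\bar F(F_x-\bar F)$ by $F_x^2-\bar F^2$. Using $\int\Delta\Gamma=0$, Mecke's formula and Taylor expansion, this term becomes, up to $o(1)$,

$$\rho_*^{-1/2}\Big\langle\sum_i\big(\pi_{x_i},\Delta\Gamma(\xi-\rho_*^{-1/2}\pi_{x_i})\big)\Big\rangle=\langle(\xi,\Delta\Gamma)\rangle+{\rm Tr}[\mathsf C\,qp^2]+o(1).$$

The term with $Y$ equals $2\iiint J_z(x,y)\cdot\mathbb E[B_z\,\Xi_x(X+y)\bar F(X+y)]$. Split $\Xi_x(X+y)$ into $\Xi_x(X)$ and its increment.

The increment is $-\rho_*^{-1}[\nabla s*(\Gamma'\pi_y)(x)+o(1)]$. By (37), (38) and the equation for ${\rm div}J^0$, it contributes $-m_*{\rm Tr}[\mathsf C\,q(1-q)]+o(1)$.

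For $\Xi_x(X)$, we use $\int J_z\,dy=0$ to subtract from $\bar F(X+y)$ its average against $s(y-z)$. The squared $L^2$ norm of the difference on $|y-z|<b$ has expectation at most $Cb^3\rho_*^{-1}\mathbb E[\nu_QW_z]$. The Young and Cauchy-Schwarz inequalities, with (38), then bound this contribution by

$$Cb\,(\mathcal W_Q\mathcal N)^{1/2}+o(1)\le\mathcal W_Q+C'b^2\mathcal N+o(1).$$

Collecting terms, with $\gamma=Cb^2$,

$$\mathcal E_Q\ge\Big\langle\frac{m_*}2\|\xi\|^2+(\xi,\Delta\Gamma)-(1+\gamma)\|\nabla s*\Gamma\|^2\Big\rangle+{\rm Tr}\big[\mathsf C\,q\,(p^2-m_*(1-q))\big]+\int_Q(\beta-\alpha)-o(1).\tag{41}$$

Let $\zeta(p)\in[0,m_*/2]$ solve $\zeta+(1+\gamma)q\zeta^2/p^2=m_*/2$, and choose $p^2c\le(1-\eta)\zeta$. Commuting $\vartheta$ with the Fourier multipliers costs $O(1/L)\|\xi\|^2$. For large $L$, the first bracket in (41) is therefore nonnegative for every $\xi$ and every value of $\Theta$.

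As $L\to\infty$, the trace divided by $\int\vartheta^2$ tends to $\int_pc\,q\,(p^2-m_*(1-q))$. We then let $\vartheta\to1$ and $p^2c\to\zeta$. Together with (39), this yields

$$\liminf_{L\to\infty}\,\liminf\frac{\mathcal E_Q}{L^3}\ge\int_p\frac1{p^2}\Big[q^2\Big(\frac{m_*^2}4-\zeta^2\Big)+m_*q(1-q)\Big(\frac{m_*}2-\zeta\Big)-\gamma q^2\zeta^2\Big].\tag{42}$$

The first two terms are nonnegative. The last is $O(b)$, since $\int_pq^2/p^2=O(1/b)$. As $b\to0$, we have $q\to1$ and $\zeta\to\frac12(\sqrt{p^4+2m_*p^2}-p^2)$. The first term then tends pointwise to the integrand of $e(m_*)$. By Fatou's lemma, the lower limit of (42) is at least $e(m_*)$.

Finally, write the sum in (36) as an integral in the variables $\varepsilon_\alpha x_\alpha$. Estimate (34) supplies an integrable lower bound. It also shows that $\liminf\mathcal E_Q\ge0$ outside the cloud. We apply Fatou's lemma in the limit (3), then as $L\to\infty$, and then as $b\to0$. This gives $K\ge\int e(m_0)-o(\Omega)$ and completes the proof of (4).

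We now return to oscillator units to discuss the result. By (8), $\mu\simeq\frac12(15Na)^{2/5}$ and $E_{\rm GP}\simeq\frac57N\mu$. Hence (4) reads

$$E_0=\Big[1+\Big(\frac{7\sqrt2}{480}+o(1)\Big)\frac{(15Na)^{6/5}}N\Big]E_{\rm GP}.\tag{43}$$

In terms of the central density $n(0)$, the relative correction is $\frac78\sqrt{\pi n(0)a^3}$. It depends on the trap only through $\bar\omega$, and on the interaction only through $a$. Using $N-1$ instead of $N$ in the GP coupling, as in [2], shifts $E_{\rm GP}$ by $O(\mu)$ and leaves (43) unchanged.

The correction exceeds the center-of-mass term $3/(5N)$ by the diverging factor $\frac{7\sqrt2}{288}(15Na)^{6/5}$, and it has the opposite sign. There is no conflict with the variational principle. The calculation in [2] uses a contact interaction, whose expectation values are not upper bounds for a true potential with the same scattering length. For $N=10^4$ and $a=0.008$, the leading correction in (43) is about one per cent, while $3/(5N)=6\times10^{-5}$.

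In summary, the exact ground state energy of a dilute trapped gas in the Thomas-Fermi regime lies above the GP value by $\frac{\sqrt2}{12}\mu^4/(\hbar\bar\omega)^3$ to leading order. The correlated state (11) attains this value to arbitrary relative accuracy, and no state does better at this order.

Our proof gives no rate for the remainder, and it does not separate kinetic from potential energy. Condition (3) also excludes traps so elongated that the transverse motion freezes out. These questions need further work.

&nbsp;

[1] F. Dalfovo, S. Giorgini, L. P. Pitaevskii, and S. Stringari, Rev. Mod. Phys. **71**, 463 (1999).

[2] W. T. Strunz, *Zero temperature correlations in trapped Bose-Einstein condensates*, arXiv:cond-mat/0003242.

[3] T. D. Lee, K. Huang, and C. N. Yang, Phys. Rev. **106**, 1135 (1957).

[4] E. Timmermans, P. Tommasini, and K. Huang, Phys. Rev. A **55**, 3645 (1997); E. Braaten and A. Nieto, Phys. Rev. B **56**, 14745 (1997).

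[5] D. Blume and C. H. Greene, arXiv:cond-mat/0009220.

[6] E. H. Lieb, R. Seiringer, and J. Yngvason, Phys. Rev. A **61**, 043602 (2000); R. Seiringer, arXiv:math-ph/0010006.

[7] P. T. Nam and A. Triay, arXiv:2106.11949; C. Brennecke, B. Schlein, and S. Schraven, arXiv:2108.11129.

[8] H.-T. Yau and J. Yin, J. Stat. Phys. **136**, 453 (2009).

[9] S. Fournais and J. P. Solovej, Ann. of Math. **192**, 893 (2020); Invent. Math. **232**, 863 (2023).

[10] G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, and B. Schlein, arXiv:2603.13084 and arXiv:2609.25314.

[11] R. Jastrow, Phys. Rev. **98**, 1479 (1955); L. Reatto and G. V. Chester, Phys. Rev. **155**, 88 (1967).

[12] X. X. Nguyen and H. Zessin, Math. Nachr. **88**, 105 (1979); A. Baddeley, J. Møller, and A. G. Pakes, Ann. Inst. Statist. Math. **60**, 627 (2008); G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge University Press, 2017), Ch. 4.

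[13] E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998). The finite-box form is Theorem 2.4 in E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, *The Mathematics of the Bose Gas and its Condensation* (Birkhäuser, 2005).

[14] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).

[15] M. Brooks, arXiv:2310.11347; C. Brennecke, M. Brooks, C. Caraci, and J. Oldenburg, arXiv:2401.00784.
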